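# Extremal order-invariant measures on causal sets and grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brightwell and Luczak showed that an extremal order-invariant measure generates a fixed causal set, up to antichains of maximal elements. This condition is necessary but not sufficient. We show that an order-invariant measure is extremal if and only if it is a limit of uniform measures on the linear extensions of finite posets, and if and only if it satisfies a sharp variance inequality. This proves a conjecture of Brightwell and Luczak, and a conjecture of Vershik that the extremal measures form a closed set.

We then classify the extremal order-invariant measures on the grid $\mathbb Z_+^d$, for every $d$. They are parametrized by frequencies, as in Thoma's theorem for $d=2$. In particular, each grid has exactly one Plancherel measure, and this measure has a limit shape.

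## 1. Introduction

This paper addresses two questions raised by the theory of order-invariant measures of Brightwell and Luczak [1, 2]. The first is how to tell whether such a measure is extremal. The second is what the extremal measures are when the underlying poset is a grid.

A *causal set* is a countably infinite poset in which each element has only finitely many elements below it. A *stem* is a finite down-set. Consider a random process that builds a labeled causal set by adding one maximal element at a time. Its law is *order-invariant* if, given the poset formed by the first $n$ elements, the order in which they arrived is a uniformly random linear extension of that poset. Every order-invariant measure is a mixture of *extremal* ones, those that are not proper convex combinations of others.

The main result of [1], Theorem 8.1 there, says that under an extremal measure the causal set is almost surely a fixed one, apart from the labels on some infinite antichains of maximal elements. As noted in [1], this does not characterize extremality.

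**Example 1.** Let $P$ consist of two incomparable infinite chains, and let $\mu_q$ take each new element from the first chain with probability $q$, independently. The average of $\mu_{1/3}$ and $\mu_{2/3}$ is order-invariant and always generates $P$, but it is not extremal. On the other hand, uniformly random linear extensions of large stems of $P$ can converge only to one of the extremal measures $\mu_q$.

Our first main result, Theorem 4.1, is that the last observation holds in complete generality: *the extremal measures are exactly the limits of uniformly random linear extensions of finite posets*. This contains Conjecture 7.7 of [1], which was proved there under an extra positive-probability hypothesis (Theorem 7.8). It also shows that the extremal measures form a closed set, as Vershik conjectured for every countable distributive lattice [18, Conjecture 1]. Theorem 4.3 adds that an extremal measure on a fixed causal set is determined by its first $n$ elements, up to $o(n)$ errors.

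**Example 2.** Let $P$ be the grid $\mathbb Z_+^d$, where $\mathbb Z_+=\{0,1,2,\dots\}$, with the coordinatewise order. For $d=2$, the stems are Young diagrams. Thoma's theorem [17], in the form given by Vershik and Kerov [22], says that an extremal measure is determined by the limiting proportions of elements in each row and each column. The measure for which all these proportions vanish is the Plancherel measure. Its limit shape was found by Logan and Shepp [11] and by Vershik and Kerov [21].

These results rest on exact formulas, or on the representation theory of the symmetric group, and neither tool is available for $d\ge3$. Vershik [19, Problem 1] asked whether an extremal measure on $\mathbb Z_+^d$ is still determined by the frequencies of down-sets. In particular, he asked how many extremal measures give frequency zero to every proper down-set. He treated measures whose frequencies are carried by lines [19, 20], and described the uniqueness of the $d$-dimensional Plancherel measure as a very long-standing problem [20, Section 3.4].

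Our second main result, Theorem 7.1, answers these questions. For every $d$, it parametrizes the extremal measures on $\mathbb Z_+^d$, identifies the sequences of stems that converge to each, and gives the limit shapes. We do not obtain closed formulas for the measures or the shapes when $d\ge3$. Nor do we obtain a comparable parametrization for an arbitrary causal set; Example 3 shows that frequencies of down-sets would not be enough.

Section 2 fixes notation. Section 3 contains the inequalities for finite posets that we need, and Section 4 deduces the results on general causal sets. Section 5 studies frequencies in a grid, and Section 6 estimates volumes of sets of order-preserving maps. In Section 7, we state and prove the classification.

We close with the sources of our tools. Leake, Lindberg and Oveis Gharan [10] proved that the chains of a distributive lattice form a local spectral expander, by bounding eigenvalues between pairs of ranks. Lemma 3.1 is a form of their bound; we include a short proof in the style of Oppenheim's trickling-down argument [12]. Inequality (3) is a case of the extension of Fishburn's inequality [6] due to Chan and Pak [4, Theorem 3.4]; see also Lam and Pylyavskyy [9]. Section 6 follows the usual pattern of variational principles for random surfaces [5, 14], developed for two-dimensional tableaux by Sun [16] and Gordenko [7]. The final step of Section 7 borrows from geometric analysis the device of combining a monotone quantity with rescaling, as for instance in Weiss [23].

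## 2. Causal sets and order-invariant measures

Subsets of a poset carry the induced order. For a finite poset $Q$, we write $e(Q)$ for the number of linear extensions, and $\nu^Q$ for the uniform measure on them. An *ordered stem* $a=a_1\cdots a_k$ is a linear extension of a stem, and $E(a)$ is the event that an enumeration begins with $a$. The set of the first $n$ elements of an enumeration is denoted by $\Xi_n$.

We use the compact space $\Omega$ of [1]. Its points are pairs $\omega=(x_1x_2\cdots,<^{\mathbb N})$, where $x_i\in[0,1]$ is the label of the $i$th element, and $<^{\mathbb N}$ is a partial order contained in the usual order on $\mathbb N$. Let $\mathcal F_k$ be the $\sigma$-field generated by the first $k$ labels and the order among the first $k$ elements. Let $\mathcal C_k$ be the space of continuous $\mathcal F_k$-measurable functions. The union of the $\mathcal C_k$ is dense in the continuous functions on $\Omega$.

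For a function $f$ on $\Omega$, let $\nu^nf(\omega)$ be the average of $f$ over all ways of re-listing the first $n$ elements of $\omega$ according to a linear extension of the poset they form. If $f\in\mathcal C_k$ and $n\ge k$, then $\nu^nf\in\mathcal C_n$. We use the following facts from [1, Theorems 4.2, 6.4 and 7.2].

- A probability measure $\mu$ is order-invariant if and only if $\mathbb E_\mu\nu^nf=\mathbb E_\mu f$ for all $n$ and all $f\in\bigcup_k\mathcal C_k$. In that case $\nu^n$ is a conditional expectation operator for $\mu$.
- If $\mu$ is extremal, then every event unaffected by finite re-listing has probability $0$ or $1$. Also, $\nu^nf\to\mathbb E_\mu f$ a.s. for each bounded measurable $f$.

We allow labels to repeat, so that the set of order-invariant measures is compact. The measures with a.s. distinct labels form a face of this set, so their extremality is unaffected by this convention.

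For finite labeled posets $Q_j$ with $|Q_j|\to\infty$, we write $\nu^{Q_j}\Rightarrow\mu$ if the expectations of every $f\in\bigcup_k\mathcal C_k$ converge. By the first fact, any such limit is order-invariant. A point $\omega$ *generates* $\mu$ if $\nu^nf(\omega)\to\mathbb E_\mu f$ for all continuous $f$.

Now let $P$ be a causal set with distinct labels. As in [2], a measure is *on $P$* if a.s. every $\Xi_n$ is a stem of $P$; the process need not exhaust $P$. The order-invariant measures on $P$ again form a face. They are the *central measures* of [18, 19, 20]. For measures on $P$, convergence of the probabilities of all the events $E(a)$ implies weak convergence. A grid has finitely many ordered stems of each length, so there the two notions agree, and the order-invariant measures on it form a compact set.

## 3. Linear extensions of finite posets

Our first inequality limits how much the set $\Xi_m$ can reveal about the beginning of a random linear extension.

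**Lemma 3.1.** *Let $Q$ be a poset with $n$ elements, and let $1\le k\le m\le n$ with $k<n$. If $f$ is a function of the first $k$ terms of a uniformly random linear extension of $Q$, then*
$$\operatorname{Var}\mathbb E[f\mid\Xi_m]\le\frac{k(n-m)}{m(n-k)}\operatorname{Var}f .$$

*Proof.* For $k\le j\le n$, set $f_j=\mathbb E[f\mid\Xi_j]$ and $a_j=\operatorname{Var}f_j$. Given $\Xi_j$, the first $j$ terms form a uniform linear extension of $\Xi_j$, independent of the later terms. So $(f_j)$ is a backward martingale, $a_n=0$, and
$$b_j:=a_j-a_{j+1}=\mathbb E\operatorname{Var}(f_j\mid\Xi_{j+1}).$$

For $n\ge3$, let $\rho_n$ be the largest correlation between a function of $\Xi_{n-2}$ and a function of $\Xi_{n-1}$, over all $n$-element posets. Any two down-sets of size $n-1$ contain a common down-set of size $n-2$, so $\rho_n<1$. Put $\kappa_n=\rho_n^2/(1-\rho_n^2)$. Applying this definition inside $\Xi_{j+2}$ gives
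$$b_{j+1}\le\kappa_{j+2}\,b_j\qquad(k\le j\le n-2).\tag{1}$$

We claim that $\kappa_n\le(n-2)/n$. For $n=3$, both $\Xi_1$ and $\Xi_2$ are non-constant only for the antichain and for a two-element chain with an isolated point. In each of these cases the largest correlation is $1/2$, so $\kappa_3=1/3$.

Let $n\ge4$, and assume the claim for smaller values. Reversing the order shows that $\rho_n$ is also the largest correlation between functions of $\Xi_1$ and $\Xi_2$. So $\kappa_n$ is the least constant such that $a_2\le\kappa_nb_1$ for every $n$-element poset and every $f$ with $k=1$. By (1) and induction, $b_j\le2b_1/(j(j+1))$ for $j\le n-2$, and also $b_{n-1}\le\kappa_nb_{n-2}$. Since $a_2=b_2+\dots+b_{n-1}$, we obtain
$$\kappa_n\le1-\frac2{n-1}+\frac{2\kappa_n}{(n-1)(n-2)}.$$
As $\kappa_n$ is finite, this rearranges to the claim.

It now follows from (1) that $j(j+1)b_j$ is nonincreasing in $j$. For $m<n$, the ratio $a_m/(1/m-1/n)$ is the average of this sequence over $m\le j<n$, with weights $1/(j(j+1))$. So this ratio is nonincreasing in $m$. Finally, $a_k\le\operatorname{Var}f$. ∎

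Next, let $\mathcal O(Q)$ be the *order polytope*, the set of order-preserving maps $T:Q\to[0,1]$. A uniform point of $\mathcal O(Q)$ is obtained by assigning the order statistics of $|Q|$ independent uniform variables according to an independent uniform linear extension. The volume of $\mathcal O(Q)$ is
$$v(Q)=e(Q)/|Q|!,\qquad\text{with } v(\varnothing)=1.\tag{2}$$

**Lemma 3.2.** *Let $B$ be a down-set of a finite poset $Q$, and let $h:Q\to(0,1]$. Let $T$ and $T'$ be uniformly distributed on the points of $\mathcal O(Q)$ and $\mathcal O(B)$, respectively, that lie below $h$. Then $T|_B$ is stochastically dominated by $T'$.*

*Proof.* The density of $T|_B$ with respect to the law of $T'$ is proportional to the volume of the set of extensions to $Q$. This is a nonincreasing function. The range of $T'$ is closed under pointwise maximum and minimum, so increasing functions of $T'$ are nonnegatively correlated, by the continuous FKG inequality [13]. The result follows. ∎

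Write $(n)_k=n(n-1)\cdots(n-k+1)$.

**Lemma 3.3.** *Let $D$ and $D'$ be stems of a poset, each with at most $n$ elements, and let $m=|D\cap D'|\ge k$. The laws of the first $k$ terms under $\nu^D$ and $\nu^{D'}$ are at total variation distance at most $1-(m)_k/(n)_k$.*

*Proof.* Let $B=D\cap D'$. Let $a$ be an ordered stem of $B$ of length $k$, with underlying set $A$. As $\varepsilon\to0$, a uniform point of $\mathcal O(D)$ is at most $\varepsilon$ throughout $A$ with probability asymptotic to $\varepsilon^kv(A)v(D\setminus A)/v(D)$. The same formula holds for $B$. Lemma 3.2 therefore gives $v(D\setminus A)/v(D)\ge v(B\setminus A)/v(B)$. By (2), this says that
$$(|D|)_k\,\nu^D(E(a))\ge(m)_k\,\nu^B(E(a)).\tag{3}$$
The same is true for $D'$. So both laws are at least $(m)_k/(n)_k$ times the corresponding law for $B$. ∎

## 4. Extremal order-invariant measures

We can now characterize extremality. The theorem applies to all order-invariant measures, whether or not the causal set they generate is fixed.

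**Theorem 4.1.** *For an order-invariant measure $\mu$, the following are equivalent:*

1. *$\mu$ is extremal;*
2. *$\mu$ is generated by some $\omega\in\Omega$;*
3. *$\nu^{Q_j}\Rightarrow\mu$ for some finite labeled posets $Q_j$ with $|Q_j|\to\infty$;*
4. *for all $n\ge k\ge1$ and all $\mathcal F_k$-measurable $f\in L^2(\mu)$,*
$$\operatorname{Var}_\mu(\nu^nf)\le\frac kn\operatorname{Var}_\mu f.$$

The implication from 2 to 1 is Conjecture 7.7 of [1]. The constant $k/n$ is best possible: equality holds for an antichain with i.i.d. labels and $f=x_1+\dots+x_k$.

*Proof.* If $\mu$ is extremal, then a.s. $\nu^nf\to\mathbb E_\mu f$ for all $f$ in a countable dense set of continuous functions. So 1 implies 2. To see that 2 implies 3, let $Q_j$ be the poset formed by the first $j$ elements of $\omega$.

Assume 3, and let $f\in\mathcal C_k$. Under $\nu^{Q_j}$, the function $\nu^nf$ is the conditional expectation of $f$ given $\Xi_n$. So Lemma 3.1 gives the inequality in 4 for $\nu^{Q_j}$, once $|Q_j|>n$. Both $f$ and $\nu^nf$ lie in $\mathcal C_n$, so the inequality passes to the limit. It extends to $L^2$ by density, since $\nu^n$ is a contraction.

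Assume 4, and suppose that $\mu=\alpha\mu_0+(1-\alpha)\mu_1$, with $0<\alpha<1$ and $\mu_0,\mu_1$ order-invariant. For $f\in\mathcal C_k$, we have $\mathbb E_{\mu_0}f=\mathbb E_{\mu_0}\nu^nf$, and hence
$$\alpha(\mathbb E_{\mu_0}f-\mathbb E_\mu f)^2\le\alpha\,\mathbb E_{\mu_0}(\nu^nf-\mathbb E_\mu f)^2\le\operatorname{Var}_\mu(\nu^nf)\longrightarrow0 .$$
Thus $\mu_0=\mu$, and $\mu$ is extremal. ∎

**Corollary 4.2.** *The extremal order-invariant measures form a closed set. For every causal set $P$, the extremal measures on $P$ are closed among the order-invariant measures on $P$.*

*Proof.* For continuous $f$, the inequality in condition 4 is preserved by weak limits. ∎

Our next result says that two different extremal measures disagree on a positive proportion of the elements they generate.

**Theorem 4.3.** *Let $\mu\ne\mu'$ be extremal order-invariant measures on a causal set $P$. There is $\varepsilon>0$ such that, for $\mu$-almost every $\omega$ and $\mu'$-almost every $\omega'$,*
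$$\limsup_{n\to\infty}\frac{|\Xi_n(\omega)\cap\Xi_n(\omega')|}n\le1-\varepsilon .$$

*Proof.* Choose an ordered stem $a$, of length $k$ say, with $\mu(E(a))\ne\mu'(E(a))$. Almost surely $\nu^{\Xi_n(\omega)}(E(a))\to\mu(E(a))$, and likewise for $\omega'$. If $\theta$ is the upper limit in the statement, then Lemma 3.3 gives $|\mu(E(a))-\mu'(E(a))|\le1-\theta^k$. ∎

For a general causal set, this disagreement need not show up in the frequency of any down-set.

**Example 3.** Take two chains $b_1<b_2<\cdots$ and $c_1<c_2<\cdots$. Add the relations $b_i<c_j$ and $c_i<b_j$ whenever $j\ge3i$. The resulting causal set $P$ has no proper infinite down-set.

For $1/4<q<3/4$, run the process $\mu_q$ of Example 1. By the law of large numbers, a.s. $\Xi_n$ is a stem of $P$ for all large $n$. Re-listing an initial segment shows that, with positive probability, this holds for all $n$. Conditioning on that event gives an order-invariant measure on $P$ under which the first chain has frequency $q$. So $P$ carries uncountably many extremal measures, and they all give the same frequency to every down-set.

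## 5. Frequencies in a grid

Let $\overline{\mathbb Z}_+=\mathbb Z_+\cup\{\infty\}$ be the one-point compactification, and let $\partial=\overline{\mathbb Z}_+^d\setminus\mathbb Z_+^d$. For a stem $D$ of $\mathbb Z_+^d$, let $\phi_D$ be the uniform probability measure on $D$, viewed as a measure on $\overline{\mathbb Z}_+^d$.

Let $\Delta_d$ be the set of probability measures $\gamma$ on the countable set $\partial$ such that
$$\gamma(z)\ge\gamma(z+e_j)\quad\text{whenever }z_j<\infty,$$
where $e_j$ is the $j$th unit vector. We give $\Delta_d$ the weak topology. For $d=2$, the numbers $\gamma(\infty,i)$ and $\gamma(i,\infty)$ are Thoma's two sequences of parameters.

For $z\in\partial$, write $S=\{i:z_i=\infty\}$ and $r=|S|$, and set
$$Z_m=Z_m(z)=\{x\in\overline{\mathbb Z}_+^d:\ x_i\ge m\text{ for }i\in S,\ \ x_j=z_j\text{ for }j\notin S\}.$$
These sets are open and closed, and they decrease to $\{z\}$. The finite points of $Z_0$ form the *flat* of $z$, which we identify with $\mathbb Z_+^r$.

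Weak convergence to a measure on $\partial$ is equivalent to convergence on all the sets $Z_m(z)$. The inequalities defining $\Delta_d$ are equivalent to the inequalities $\gamma(Z_m)\ge\gamma(Z_m+e_j)$ for $j\notin S$. It follows that $\Delta_d$ is compact, and contains every limit of measures $\phi_D$ with $|D|\to\infty$.

Our aim in this section is to show that $\phi_{\Xi_n}$ converges, at a rate that keeps track of the scale $n^{1/r}$ within each flat. We start with a count.

**Lemma 5.1.** *A stem of $\mathbb Z_+^r$ with $b$ elements can be partitioned into at most $(r+1)b^{1-1/r}$ chains. A poset with $b$ elements that is partitioned into $w$ chains has at most $\exp(2\sqrt{Nbw})$ order-preserving maps to $\{1,\dots,N\}$.*

*Proof.* Let $\ell=\lfloor b^{1/r}\rfloor$. The elements with all coordinates less than $\ell$ are covered by $\ell^{r-1}$ lines. An element with $x_i\ge\ell$ lies on a line in direction $i$ that contains more than $b^{1/r}$ elements of the stem. There are at most $b^{1-1/r}$ such lines for each $i$.

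A chain with $k$ elements has at most
$$\binom{k+N}k=\sum_i\binom ki\binom Ni\le e^{2\sqrt{kN}}$$
order-preserving maps. Multiply over the chains, and use the Cauchy–Schwarz inequality. ∎

For a subset $B$ of a finite poset $D$, define the *cost* of $B$ by
$$c_D(B)=\log\frac{v(B)\,v(D\setminus B)}{v(D)}\ \ge0.$$
Thus $e^{-c_D(B)}$ is the probability that independent uniform points of $\mathcal O(B)$ and $\mathcal O(D\setminus B)$ together form a point of $\mathcal O(D)$. Since $v(D\setminus B')\le v(B\setminus B')v(D\setminus B)$, we have
$$c_D(B')\le c_D(B)+c_B(B')\qquad\text{for }B'\subseteq B\subseteq D.\tag{4}$$

The next lemma is the key to this section.

**Lemma 5.2.** *There is a constant $C_d$ such that, for every stem $D$ of $\mathbb Z_+^d$ with $n$ elements, every $m\ge1$ and every $j$,*
$$c_D(\{x\in D:x_j<m\})\le C_d\,n\,(m/n^{1/d})^{1/8}.$$

The point is that a slab of thickness much less than $n^{1/d}$ is nearly independent of the rest of $D$, even if it holds a large share of the elements.

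*Proof.* Take $j=d$, and put $\delta=m/n^{1/d}$. A down-set $B$ always has cost at most $n\log2$, as one sees from maps that are below $1/2$ on $B$ and above $1/2$ elsewhere. So we may assume that $\delta\le1/4$. If $d=1$, the cost is $\log\binom nm\le2\sqrt{mn}$. So we may also assume that $d\ge2$. Set
$$M=\lceil m\delta^{-1/2}\rceil,\qquad N=\lceil m\delta^{-3/4}\rceil ,$$
and note that $2m\le M\le n^{1/d}$.

Let $D_i=\{y\in\mathbb Z_+^{d-1}:(y,i)\in D\}$ be the layers of $D$, so that $D_0\supseteq D_1\supseteq\cdots$. Let $U_i=\{x\in D:x_d\ge i\}$. Each $u\in\mathcal O(U_M)$ defines a ceiling $h_u$, equal to $u(y,M)$ for $y\in D_M$ and to $1$ elsewhere. For $i<M$, let $q_i(u)$ be the proportion of $\mathcal O(D_i)$ that lies below $h_u$. By Lemma 3.2,
$$q_0\ge q_1\ge\dots\ge q_{M-1}.$$

Take $u$ uniform in $\mathcal O(U_M)$, and write
$$R=\prod_{m\le i<M}q_i,\qquad v_*=v(U_M)\prod_{i<M}v(D_i).$$
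Discarding the relations between different layers below $M$ gives
$$v(D\setminus U_m)\,v(U_m)\le v_*\,\mathbb ER.\tag{5}$$

For a lower bound on $v(D)$, fix $u$ with positive values. Let $T_i$ be uniform on the part of $\mathcal O(D_i)$ below $h_u$. By Lemma 3.2 and Strassen's theorem [15], we can couple $T_0,\dots,T_{M-1}$ so that $T_i\le T_{i+1}$ on $D_{i+1}$.

Let $\pi_i$ be the law of the rounded map $\lceil NT_i\rceil$, and let $A$ be the product of the sizes of the supports of the $\pi_i$. The sum of the entropies of the $\pi_i$ is at most $\log A$. Hence some outcome $(g_0,\dots,g_{M-1})$ of the coupled rounded maps satisfies
$$g_i\le g_{i+1}\text{ on }D_{i+1},\qquad\prod_i\pi_i(g_i)\ge1/A.$$
By Lemma 5.1 and concavity, the first $M$ layers split into at most $dM(n/M)^{1-1/(d-1)}\le dn^{1-1/d}$ chains. Therefore
$$\log A\le2n\sqrt{dN/n^{1/d}}=O(n\delta^{1/8}).$$

Now choose any maps $T_i\in\mathcal O(D_i)$ below $h_u$ that round to $g_i$. Define $T(y,i)=T_i(y)+i/N$ for $i<M$, and $T=u+M/N$ on $U_M$. Since $T_i\le T_{i+1}+1/N$ on $D_{i+1}$, the map $T$ is order-preserving on $D$. Its values lie in $[0,1+M/N]$. Integrating over $u$, we get
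$$(1+M/N)^n\,v(D)\ge v_*\,e^{-O(n\delta^{1/8})}\ \mathbb E\prod_{i<M}q_i.\tag{6}$$

It remains to compare the expectations in (5) and (6). With probability $2^{-|U_M|}$, we have $u\ge1/2$ everywhere, and then $q_i\ge2^{-|D_i|}$ for each $i$. So $\mathbb ER\ge2^{-n}$. Since the $q_i$ are nonincreasing, $\prod_{i<m}q_i\ge R^\tau$, where $\tau=m/(M-m)\le2\delta^{1/2}$. By Jensen's inequality,
$$\mathbb E\prod_{i<M}q_i\ge(\mathbb ER)^{1+\tau}\ge2^{-\tau n}\,\mathbb ER .$$
Combining this with (5), (6) and $M/N\le2\delta^{1/4}$ completes the proof. ∎

Fix $z\in\partial$, with $r$ infinite coordinates. We can pass from $D$ to $D\cap Z_m$ by at most $2d$ cuts. For each $j\notin S$, remove the slab $x_j<z_j$, and then keep only the bottom layer in direction $j$. After that, remove the slab $x_i<m$ for each $i\in S$. Each cut is applied to a translate of a stem in some dimension. So Lemma 5.2 and (4) give, for $|D|=n$,
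$$c_D(D\cap Z_m)\le C_z\,n\,\beta(n,m)^2,\qquad\text{where }\ \beta(n,m)=n^{-1/(16d)}+(m/n^{1/r})^{1/16}.\tag{7}$$
Here and below, $C_z$ denotes a constant depending only on $z$ and $d$.

**Lemma 5.3.** *Let $\mu$ be an order-invariant measure on $\mathbb Z_+^d$. Almost surely, $\phi_{\Xi_n}$ converges weakly to some $\gamma\in\Delta_d$, and for each $z\in\partial$, all sufficiently large $n$ and all $m\ge0$,*
$$|\phi_{\Xi_n}(Z_m)-\gamma(Z_m)|\le C_z\beta(n,m).\tag{8}$$
*Moreover, if $D_j$ are stems with $\nu^{D_j}\Rightarrow\mu$ and $\phi_{D_j}\Rightarrow\gamma'$, then $\gamma=\gamma'$ a.s.*

*Proof.* Let $|D|=n$ and $B\subseteq D$. Delete all relations between $B$ and $D\setminus B$. In a uniform linear extension of the resulting poset, the positions occupied by $B$ form a uniformly random subset. Conditioning on an event of probability $e^{-c_D(B)}$ recovers $\nu^D$. So Hoeffding's inequality for sampling without replacement [8] gives
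$$\nu^D\big(|\phi_{\Xi_k}(B)-\phi_D(B)|>u\big)\le2\exp\big(c_D(B)-2ku^2\big).$$

Take $B=D\cap Z_m$ and $n/2\le k\le n$, and let $u$ be a large constant multiple of $\beta(n,m)$. By (7), the right-hand side is at most $2e^{-\sqrt n}$. We need only consider $m<n$, as otherwise $\beta(n,m)\ge1$.

By conditioning on $\Xi_n$, we may apply this estimate under $\mu$, or under $\nu^{D_j}$ for $n\le|D_j|$. Take a union bound, and add the errors along $k,2k,4k,\dots,n$; they decrease geometrically. We find that, with probability at least $1-\sum_{n\ge k_0}2n^2e^{-\sqrt n}$,
$$|\phi_{\Xi_k}(Z_m)-\phi_{\Xi_n}(Z_m)|\le C_z\beta(k,m)\qquad\text{for all }n\ge k\ge k_0\text{ and all }m.$$
Under $\mu$, this gives the convergence and (8).

For the last assertion, work under $\nu^{D_j}$ and take $n=|D_j|$. Letting $j\to\infty$ and then $k\to\infty$ shows that $\phi_{\Xi_k}(Z_m)\to\gamma'(Z_m)$ in $\mu$-probability. ∎

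## 6. Volumes of sets of order-preserving maps

In this section, we fix a dimension $r$, and estimate the volume of the set of order-preserving maps that follow a given large-scale profile. For a vector $x$, we write $|x|=\sum_i|x_i|$; for a subset of $\mathbb R^r$, the same symbol denotes Lebesgue measure.

Our basic tool lets us assemble maps defined on well-separated pieces.

**Lemma 6.1.** *Let $Q\subset\mathbb Z_+^r$ be finite, let $F:Q\to\mathbb R$ be order-preserving, and let $\varepsilon>0$. Let $B_1,\dots,B_l$ be subsets of $Q$, and let $0<w_j\le w$ be such that $|x-y|\ge(w_i+w_j)/\varepsilon$ for $x\in B_i$, $y\in B_j$ and $i\ne j$. Let $A_j$ be the volume of the set of order-preserving maps on $B_j$ that are within $w_j$ of $F$. Then the order-preserving maps $T$ on $Q$ satisfying $|T(x)-F(x)|\le w+\varepsilon(2|x|+1)$ for all $x$ have volume at least*
$$\varepsilon^{|Q\setminus\bigcup_jB_j|}\prod_jA_j.$$

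*Proof.* Choose such a map on each $B_j$, and add $\varepsilon|x|$ to it. By the separation condition, the result $T_0$ is order-preserving on $B=\bigcup_jB_j$. Extend it to $Q$ by
$$T_0(x)=\max\Big(F(x)+\varepsilon|x|-w,\ \max_{y\in B,\ y\le x}T_0(y)\Big).$$
This extension is order-preserving and within $w$ of $F(x)+\varepsilon|x|$. Add $\varepsilon|x|$ once more. We may then add an arbitrary number from $[0,\varepsilon]$ at each point outside $B$, and the map remains order-preserving. Fubini's theorem gives the bound. ∎

For $p\in[0,\infty)^r$, let $A_\ell(p,\eta)$ be the volume of the set of order-preserving maps $T:\{1,\dots,\ell\}^r\to\mathbb R$ with $|T(x)-p\cdot x|\le\eta\ell$ for all $x$. Define
$$s(p)=\inf_{\eta>0}\ \limsup_{\ell\to\infty}\ \ell^{-r}\log A_\ell(p,\eta),\qquad\sigma(p)=e^{s(p)}.$$

**Lemma 6.2.** *For every $\eta_0>0$, we have $\liminf_\ell\ell^{-r}\log A_\ell(p,\eta_0)\ge s(p)$. The function $\sigma$ is symmetric in the coordinates and satisfies*
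$$\min_ip_i\le\sigma(p)\le e\min_ip_i.$$
*On $(0,\infty)^r$, it is concave and homogeneous of degree one.*

*Proof.* The maps $p\cdot x+u_x$ with $0\le u_x\le\min_ip_i$ give the lower bound on $\sigma$. Each line in direction $i$ contributes volume at most $((p_i+2\eta)\ell)^\ell/\ell!$, which gives the upper bound. Symmetry and homogeneity follow from the definition.

For the first assertion, suppose that $s(p)>-\infty$. Fix $0<\varepsilon<\eta_0/(2r)$ and a small $\kappa>0$. Choose $\ell\ge1/\kappa$ with
$$\log A_\ell(p,\varepsilon\kappa/2)\ge(s(p)-\kappa)\ell^r.$$
Pack a large cube with cubes of side $\ell$ at mutual distance at least $\kappa\ell$, leaving a proportion $O(\kappa)$ uncovered. Lemma 6.1, with $F(x)=p\cdot x$ and $w_j=\varepsilon\kappa\ell/2$, shows that the lower limit is at least $s(p)-O(\kappa)$. The implied constant depends only on $p$, $\varepsilon$ and $r$, so we may let $\kappa\to0$.

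A convex combination of maps counted by $A_\ell(p,\eta)$ and $A_\ell(p',\eta)$ is counted by the corresponding combination of $p$ and $p'$. So the Brunn–Minkowski inequality and the first assertion show that $s$ is concave. Hence $\{\sigma\ge1\}$ is convex, and $\sigma$ is concave by homogeneity. ∎

An order-preserving real function $f$ on $(0,\infty)^r$ is differentiable almost everywhere [3], and we write $\nabla f$ for its pointwise gradient. If $f$ is bounded, then $\partial_1f$ is integrable on bounded sets. Since $s(p)\le p_1$, so is the positive part of $s(\nabla f)$.

**Lemma 6.3.** *Let $K\subset(0,\infty)^r$ be bounded and open, and let $L\to\infty$ along a sequence. Let $B_L$ be sets of positive integer vectors such that the sets $B_L/L$ are uniformly bounded and $|B_L|/L^r\to|K|$. Suppose that, for each compact $C\subset K$, the set $B_L$ eventually contains all integer points of $LC$. Let $f:(0,\infty)^r\to[0,t]$ be order-preserving.*

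*(a) We have*
$$\liminf L^{-r}\log\big((tL)^{|B_L|}v(B_L)\big)\ge\int_Ks(\nabla f).$$

*(b) Let $F_L$ be order-preserving on $B_L$, with $F_L(\lfloor Lx\rfloor)/L\to f(x)$ for almost every $x\in K$. Let $\mathcal N_L$ be the set of order-preserving maps $B_L\to[0,tL]$ within $w_L$ of $F_L$, where $w_L=o(L)$. Then*
$$\limsup L^{-r}\log\operatorname{vol}\mathcal N_L\le\int_Ks(\nabla f).$$

*Proof.* Suppose we are given $\kappa>0$, an integrable function $g$ on $K$, and a positive function $\eta$ on $K$. The Lebesgue differentiation theorem and the Vitali covering theorem provide finitely many disjoint closed cubes $C_j\subset K$, with centers $x_j$ and sides $\delta_j\le1$, such that:

- the cubes cover all of $K$ except measure at most $\kappa$;
- $\big|\sum_j|C_j|g(x_j)-\int_Kg\big|\le\kappa$;
- on a neighborhood of $C_j$, the function $f$ is within $\eta(x_j)\delta_j$ of its tangent affine function at $x_j$.

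(a) We may assume that the integral is finite. Fix a small $\varepsilon>0$, and take $g=s(\nabla f)$ and $\eta=\varepsilon\kappa/4$. Shrink each $C_j$ about its center by the factor $1-\kappa$, and let $B_j$ be a largest lattice cube in $L$ times the result.

Lemma 6.1 applies with $F(x)=Lf(x/L)$ and $w_j=2\eta\delta_jL$. By Lemma 6.2, $\log A_j\ge|B_j|(g(x_j)-o(1))$. The maps produced by Lemma 6.1 take values in a fixed interval of length $(t+O(\varepsilon))L$. Rescaling this interval to $[0,tL]$ changes the logarithm of the volume by $O(\varepsilon L^r)$. The lower limit in (a) is therefore at least
$$(1-\kappa)^r\sum_j|C_j|g(x_j)-O(\kappa|\log\varepsilon|)-O(\varepsilon).$$
Let $\kappa\to0$, and then $\varepsilon\to0$.

(b) Take $g=\max(s(\nabla f),-A)$ for a large constant $A$. Choose $\eta(x)$ so that
$$\limsup_\ell\ell^{-r}\log A_\ell(\nabla f(x),4\eta(x))\le g(x)+\kappa.$$
By monotonicity, the values of $F_L/L$ on $LC_j$ are trapped between its values at finitely many nearby points of convergence. Hence, for large $L$, every map in $\mathcal N_L$ is within $3\eta(x_j)\delta_jL$ of the rescaled tangent function throughout $LC_j$. So a largest lattice cube in $LC_j$ contributes volume at most $\exp(L^r|C_j|(g(x_j)+\kappa+o(1)))$.

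There remain $b\le2\kappa L^r$ points, lying on $O(L^{r-1})$ lines in the first coordinate direction. If these lines contain $k_1,k_2,\dots$ of the points, their contribution is at most
$$\prod_i\frac{(tL)^{k_i}}{k_i!}\le\frac{(O(L^r))^b}{b!}\le\exp\big(O(\kappa\log(1/\kappa))L^r\big).$$
Let $\kappa\to0$, and then $A\to\infty$. ∎

We now define the shape that will appear in the limit, by the Wulff construction. For $x\in(0,\infty)^r$, put
$$\sigma^*(x)=\min\{x\cdot p:\sigma(p)\ge1\}.$$
By Lemma 6.2, the minimum is attained, and $|x|/e\le\sigma^*(x)\le|x|$. The function $\sigma^*$ is concave, increasing and homogeneous of degree one. Any minimizing $p$ has $\sigma(p)=1$ and is a supergradient of $\sigma^*$ at $x$. So, for almost every $x$, we have $\sigma(\nabla\sigma^*(x))=1$, and for all $p\in(0,\infty)^r$,
$$x\cdot p\ge\sigma^*(x)\sigma(p),\quad\text{with equality only if }p\text{ is a multiple of }\nabla\sigma^*(x).\tag{9}$$

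Let $G_r$ be the constant multiple of $(\sigma^*)^r$ for which $|\{G_r\le b\}|=b$ for all $b>0$.

## 7. Description of extremal order-invariant measures on grids

Let $\gamma\in\Delta_d$. For $z\in\partial$, with $S$ and $r$ as in Section 5, let $W_n^z$ be the set of points $x$ in the flat of $z$ such that
$$G_r\big((x_i+1)_{i\in S}\big)\le\gamma(z)\,n.$$
Set $W_n(\gamma)=\bigcup_zW_n^z$.

We have $|W_n^z|\le\gamma(z)n$ and $|W_n^z|/n\to\gamma(z)$. For each fixed $m$, all but $o(n)$ points of $W_n^z$ lie in $Z_m(z)$. So two different sets $W_n^z$ overlap in $o(n)$ points. The monotonicity of $\gamma$ makes $W_n(\gamma)$ a down-set. It is thus a stem with at most $n$ elements, $|W_n(\gamma)|/n\to1$, and $\phi_{W_n(\gamma)}\Rightarrow\gamma$.

This section is devoted to the following classification.

**Theorem 7.1.** *Let $d\ge1$.*

1. *For each $\gamma\in\Delta_d$, there is exactly one order-invariant measure $\mu_\gamma$ on $\mathbb Z_+^d$ under which $\phi_{\Xi_n}\Rightarrow\gamma$ a.s. The map $\gamma\mapsto\mu_\gamma$ is a homeomorphism from $\Delta_d$ onto the set of extremal order-invariant measures on $\mathbb Z_+^d$.*
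2. *For stems $D_j$ with $|D_j|\to\infty$, we have $\nu^{D_j}\Rightarrow\mu_\gamma$ if and only if $\phi_{D_j}\Rightarrow\gamma$.*
3. *Under $\mu_\gamma$, almost surely $|\Xi_n\,\triangle\,W_n(\gamma)|=o(n)$.*

The finite points of each $Z_m(z)$ form the difference of two down-sets. So the frequencies of down-sets determine $\gamma$, and hence the measure, which answers Vershik's question for grids.

The only order-invariant measure under which every proper down-set a.s. has frequency zero is the one with $\gamma(\infty,\dots,\infty)=1$. This is the $d$-dimensional Plancherel measure. It is the limit of the uniform linear extensions of any sequence of boxes whose sides all tend to infinity. Its limit shape is $\{G_d\le1\}$, a bounded set whose complement in the orthant is convex.

The main task is part 3. We shall show that every scaling limit of the process within a flat maximizes the integral of Lemma 6.3, and that only one profile does so at all scales.

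Fix an order-invariant measure $\mu$ on $\mathbb Z_+^d$. Let $\operatorname{pos}(x)$ be the step at which $x$ is generated, or $\infty$ if $x$ never appears.

**Lemma 7.2.** *Almost surely, as $n\to\infty$ and uniformly over $B\subseteq\Xi_n$, the set of $T\in\mathcal O(B)$ within $2/\log n$ of $\operatorname{pos}/n$ has volume at least*
$$v(B)\exp\big(-c_{\Xi_n}(B)-o(n)\big).$$

*Proof.* Put $N=\lceil\log n\rceil$. Given $\Xi_n$, Lemma 5.1 shows that the map $\lceil N\operatorname{pos}/n\rceil$ on $\Xi_n$ has at most $A_n$ possible values, for a deterministic sequence $A_n=e^{o(n)}$. The value that occurs has conditional probability below $1/(n^2A_n)$ with probability at most $n^{-2}$. By the Borel–Cantelli lemma, a.s. a proportion at least $e^{-o(n)}$ of the linear extensions of $\Xi_n$ put every element $x$ within $n/\log n$ of position $\operatorname{pos}(x)$.

With probability tending to $1$, for every $k$ the $k$th of $n$ uniform order statistics is within $1/\log n$ of $k/n$. So the points of $\mathcal O(\Xi_n)$ within $2/\log n$ of $\operatorname{pos}/n$ have volume at least $e^{-o(n)}v(\Xi_n)$. This volume is at most $v(\Xi_n\setminus B)$ times the volume in the statement. ∎

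Now fix an outcome for which the conclusions of Lemmas 5.3 and 7.2 hold, with limit $\gamma$. Fix also $z\in\partial$ with $\alpha:=\gamma(z)>0$, and identify its flat with $\mathbb Z_+^r$. For real $L>0$, define
$$H_L(x)=\alpha L^{-r}\operatorname{pos}(\lfloor Lx\rfloor),\qquad x\in(0,\infty)^r .$$

By Helly's selection theorem, the order-preserving functions from $(0,\infty)^r$ to $[0,\infty]$, identified when equal a.e., form a compact metrizable space under a.e. convergence. Let $\mathcal H$ be the set of limit points of $H_L$ as $L\to\infty$. It is compact. Since $H_{uL}(x)=u^{-r}H_L(ux)$, it is invariant under the rescalings $H\mapsto u^{-r}H(u\,\cdot)$.

**Lemma 7.3.** *Let $H\in\mathcal H$, and write $K_t=\{H<t\}$. Then $H$ is finite and positive, $|K_t|=t$ for all $t>0$, and $\sigma(\nabla H)>0$ a.e. Moreover,*
$$\int_{K_t}\log\frac{\sigma(\nabla f)}{\sigma(\nabla H)}\le0\tag{10}$$
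*for every order-preserving $f:(0,\infty)^r\to[0,t]$ for which the integrand is bounded below.*

*Proof.* We work along a sequence with $H_L\to H$. Fix $t,\varepsilon>0$, and put
$$n=\lfloor tL^r/\alpha\rfloor,\qquad m=\lceil\varepsilon L\rceil,\qquad B_L=\Xi_n\cap Z_m.$$
The unit cells at the points of $B_L$, scaled by $1/L$, make up $\{H_L\le t\}\cap[m/L,\infty)^r$. These sets are uniformly bounded, because $H_L(x)\ge\alpha\prod_ix_i$. The same inequality shows that $H$ is positive.

Since $\gamma(Z_m)\to\alpha$ as $m\to\infty$, estimate (8) gives
$$\limsup_{L}\big||B_L|/L^r-t\big|\le Ct\,(\varepsilon/t^{1/r})^{1/16},\tag{11}$$
with $C$ independent of $t$ and $\varepsilon$. Letting $L\to\infty$ and then $\varepsilon\to0$, we find that $|\{H<t\}|\le t\le|\{H\le t\}|$. As this holds for every $t$, both measures equal $t$.

Let $K$ be the interior of $K_t\cap(\varepsilon,\infty)^r$. The boundary of a down-set is null, and so is $\{H=t\}$. Hence $|B_L|/L^r\to|K|$. By (11), $K$ is nonempty when $t$ is large in terms of $\varepsilon$. Thus $H(\varepsilon,\dots,\varepsilon)<\infty$ for every $\varepsilon$, and $H$ is finite.

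Each point of $K$ lies strictly below another point of $K$ at which $H_L\to H$. So $K$ and $B_L$ satisfy the hypotheses of Lemma 6.3. Apply Lemma 7.2 to $B_L$, multiplying all maps by $tL$. Bound the volume appearing there from above by Lemma 6.3(b), with the profile $\min(H,t)$. Bound $v(B_L)$ from below by Lemma 6.3(a), and bound the cost by (7). This yields
$$\int_Ks(\nabla f)\le\int_Ks(\nabla H)+C'\varepsilon^{1/8}\tag{12}$$
for every order-preserving $f$ with values in $[0,t]$, where $C'$ depends on $t$ but not on $\varepsilon$.

Taking $f$ affine on $K$, with positive gradient, shows that $s(\nabla H)$ is integrable on $K$. In particular, $\sigma(\nabla H)>0$ a.e. We may now subtract in (12), and (10) follows from Fatou's lemma as $\varepsilon\to0$. ∎

**Lemma 7.4.** *The only element of $\mathcal H$ is $G_r$.*

The idea is to measure the distance between the sets $\{H<a\}$ and $\{G_r<a\}$ by a quantity that (10) forces to be convex in $a$.

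*Proof.* Write $G=G_r$, and take $H\in\mathcal H$. We use polar coordinates $x=b^{1/r}\theta$, where $b=G(x)$ and $G(\theta)=1$. Then $dx=db\,d\rho(\theta)$ for a probability measure $\rho$. Set
$$h_\theta(b)=H(b^{1/r}\theta),\qquad J=\frac{\sigma(\nabla G)}{\sigma(\nabla H)}.$$
Almost everywhere, $h_\theta'(b)=x\cdot\nabla H/(rb)>0$ and $\sigma(\nabla G)=rb/\sigma^*(x)$. So (9) gives
$$J\ge1/h_\theta',\quad\text{with equality only where }\nabla H\text{ is a multiple of }\nabla G.\tag{13}$$

The function $h_\theta$ increases from $0$ to $\infty$. Let $g_\theta(a)=\sup\{b:h_\theta(b)<a\}$ be its inverse. Then
$$\int g_\theta(a)\,d\rho=|K_a|=a.$$
For almost every $\theta$, we have $h_\theta'>0$ a.e., so preimages of null sets under $h_\theta$ are null. For these $\theta$, the function $g_\theta$ is locally absolutely continuous, and $g_\theta'(h_\theta(b))=1/h_\theta'(b)$ a.e.

Put $\lambda=\lambda_\theta(a)=g_\theta(a)/a$ and $Y(\lambda)=\sqrt{1+\lambda^2}$, and define
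$$V_H(a)=\int aY(\lambda_\theta(a))\,d\rho=\int\sqrt{a^2+g_\theta(a)^2}\,d\rho .$$
This is a continuous function of $a$, and
$$\sqrt2\,a\le V_H(a)\le2a.\tag{14}$$

*We claim that $V_H$ is convex.* Let $\chi\ge0$ be smooth, with compact support in some interval $(0,t)$. Set $\psi(a,b)=\chi(a)Y'(b/a)$. Its partial derivatives are
$$\psi_1=\chi'(a)Y'(b/a)-\chi(a)\frac b{a^2}Y''(b/a),\qquad\psi_2=\frac{\chi(a)}aY''(b/a).$$
Thus $\psi_1$ is bounded and $\psi_2\ge0$. For small $\eta>0$, the function $a+\eta\psi(a,b)$ is nondecreasing in both variables, and equals $a$ outside the support of $\chi$. So
$$f=\min\big(H+\eta\psi(H,G),\,t\big)$$
is order-preserving, with values in $[0,t]$.

On $K_t$, we have $\nabla f=(1+\eta\psi_1)\nabla H+\eta\psi_2\nabla G$ a.e. Since $\sigma$ is concave and homogeneous,
$$\frac{\sigma(\nabla f)}{\sigma(\nabla H)}\ge1+\eta(\psi_1+\psi_2J).$$
Substitute this in (10), divide by $\eta$, and let $\eta\to0$. Fatou's lemma gives
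$$\int(\psi_1+\psi_2J)\,dx\le0.\tag{15}$$

Along almost every ray, the substitution $b=g(a)$ gives
$$\int(\psi_1+\psi_2/h')\,db=\int(\psi_1g'+\psi_2g'^2)\,da,$$
where we have dropped the subscript $\theta$. Using $g'=\lambda+a\lambda'$, we find that
$$\psi_1g'+\psi_2g'^2=\chi'\cdot\big(aY(\lambda)\big)'+\Big(\chi\cdot\big(\lambda Y'(\lambda)-Y(\lambda)\big)\Big)'+\chi\,a\,Y''(\lambda)\lambda'^2 .$$
The middle term integrates to zero. Integrate the first term by parts, and then integrate over $\theta$. Inequality (15) becomes
$$\int\chi''V_H\,da\ \ge\ \iint\chi\,a\,Y''(\lambda)\lambda'^2\,da\,d\rho+\int\psi_2\,(J-1/h')\,dx .\tag{16}$$
Both terms on the right are nonnegative, so $V_H$ is convex.

*We claim next that $H=G$ if $V_H$ is linear.* In that case, both terms on the right of (16) vanish for every $\chi$. From the first term, $\lambda_\theta$ is constant for almost every $\theta$. So $H$ is homogeneous of degree $r$ along almost every ray. For $x$ and $y$ on such rays, monotonicity gives
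$$|\log H(x)-\log H(y)|\le r\max_i|\log x_i-\log y_i|.$$
Using monotonicity again, $H$ is locally Lipschitz and homogeneous on all of $(0,\infty)^r$.

From the second term and (13), $\nabla H$ is a.e. a multiple of $\nabla G$. Since $x\cdot\nabla H=rH$ and $x\cdot\nabla G=rG$, it follows that $\nabla\log H=\nabla\log G$ a.e. So $H/G$ is constant, and the constant is $1$ because $|K_t|=t$. This proves the second claim.

Finally, let $H\in\mathcal H$ be arbitrary. By convexity and (14), the ratio $V_H(a)/a$ is nondecreasing in $a$, and has a finite limit $c$ as $a\to\infty$. Let $\tilde H\in\mathcal H$ be a limit of the rescalings $u^{-r}H(u\,\cdot)$ along some sequence $u\to\infty$.

For each $a$, the sets on which these rescalings are less than $a$ all have measure $a$. So a.e. convergence implies that they converge to $\{\tilde H<a\}$ in the measure of the symmetric difference. For any two profiles, the values of $V$ at $a$ differ by at most the measure of this symmetric difference. Hence
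$$V_{\tilde H}(a)=\lim u^{-r}V_H(u^ra)=ca .$$
By the second claim, $\tilde H=G$, and so $c=\sqrt2$. Now $V_H(a)/a$ is nondecreasing, is at least $\sqrt2$, and tends to $\sqrt2$. It is therefore constant, and $H=G$. ∎

*Proof of Theorem 7.1.* Suppose that $\mu$ is order-invariant, and that $\phi_{\Xi_n}\Rightarrow\gamma$ a.s. for a fixed $\gamma\in\Delta_d$. By Lemma 7.4, a.s. $H_L\to G_r$ for every $z$ with $\gamma(z)>0$. Taking $L=(\gamma(z)n)^{1/r}$ gives
$$|\Xi_n\cap W_n^z|/n\to\gamma(z).$$
We add these limits over larger and larger finite sets of $z$, recalling that the overlaps have size $o(n)$. As $|W_n(\gamma)|\le n$, we conclude that
$$|\Xi_n\,\triangle\,W_n(\gamma)|=o(n)\quad\text{a.s.}\tag{17}$$

By Lemma 3.3 and bounded convergence, every ordered stem $a$ now satisfies
$$\mu(E(a))=\lim_n\mathbb E_\mu\,\nu^{\Xi_n}(E(a))=\lim_n\nu^{W_n(\gamma)}(E(a)).$$
So $\mu$ is determined by $\gamma$, and it is extremal by Theorem 4.1.

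For existence, take any $\gamma\in\Delta_d$, and any limit point of the measures $\nu^{W_n(\gamma)}$. By the last assertion of Lemma 5.3, this limit has $\phi_{\Xi_n}\Rightarrow\gamma$ a.s. Thus $\mu_\gamma$ exists, and (17) is part 3.

Conversely, the limit in Lemma 5.3 is unaffected by finite re-listing, so it is a.s. constant under any extremal measure. Therefore $\gamma\mapsto\mu_\gamma$ is a bijection from $\Delta_d$ to the set of extremal measures.

For part 2, every subsequence of $(D_j)$ has a further subsequence along which both $\phi_{D_j}$ and $\nu^{D_j}$ converge. If the first limit is $\gamma'$, then the second is $\mu_{\gamma'}$, by Lemma 5.3 and uniqueness. Both implications follow.

It remains to prove continuity. Let $\gamma_j\to\gamma$, and fix metrics for the two weak topologies. Choose $D_j=W_{n_j}(\gamma_j)$, with $n_j$ so large that $|D_j|\ge j$, that $\phi_{D_j}$ is within $1/j$ of $\gamma_j$, and that $\nu^{D_j}$ is within $1/j$ of $\mu_{\gamma_j}$. Then $\phi_{D_j}\Rightarrow\gamma$, so $\nu^{D_j}\Rightarrow\mu_\gamma$ by part 2. Hence $\mu_{\gamma_j}\to\mu_\gamma$. Since $\Delta_d$ is compact, the bijection is a homeomorphism. ∎
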